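# Normalisation for Higher Observational Type Theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Higher observational type theory (HOTT) is a form of homotopy type theory in which identity types come from parametricity, there is no interval, and univalence computes. We prove normalisation for it. We specify HOTT as a generalised algebraic theory with $\Pi$, $\Sigma$, natural numbers and a hierarchy of univalent universes. Its filling operations have computation rules for every type former in every dimension. We show that each open term has exactly one normal form. It follows that conversion and type checking are decidable and that type formers are injective. The proof glues the syntax to presheaves over weakenings and Bezem–Coquand–Huber cubes.

## 1 Introduction

In homotopy type theory, equality is characterised separately for each type. Pairs are equal when their components are, functions when they preserve equality, and types when they are equivalent. If these facts are obtained from axioms, computation gets stuck. Cubical type theories restore computation by adding an interval. HOTT, proposed by Altenkirch, Kaposi and Shulman [15], instead builds the characterisations into the rules for identity types.

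*From parametricity to identity.* The parametricity translation equips each type with a relation of just this shape, except that nothing can be transported along it. Altenkirch, Chamoun, Kaposi and Shulman [1] made the translation part of the syntax without using an interval, and proved canonicity. They presented this as a first step towards HOTT. The remaining steps that they listed include replacing spans by indexed relations, adding Kan fibrancy, and proving normalisation. The last of these is what a proof assistant depends on, because a type checker has to compare open terms. We carry out all three.

**Main theorem.** *In the theory of Definition 3.7 the universes are univalent. Every term in every context has exactly one normal form, and distinct terms have distinct normal forms. Conversion and type checking are decidable, type formers are injective, and every closed natural number is a numeral.*

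*Where the difficulty lies.* Let $p$ be a variable identifying $\mathbb N$ with $\mathbb N$ in the universe. As a line of types, $p$ is stuck, but its endpoints are not. Transporting $0$ along $p$ gives a stuck number, joined to $0$ by a stuck line. So being stuck is not preserved by taking faces, although the syntax has no interval variables with which to track this.

The computation rules also make types larger. Filling a box in the universe creates a new type. Filling in that type calls for filling in $\Sigma$ and identity types built from the whole box.

*The method.* We attach computability witnesses to cubes of terms. A witness for a stuck cube records the subcomplex on which it is not stuck. Everywhere else it stores neutral forms, and we ask for *no* compatibility between these. Thus we never have to define an action of degeneracies, symmetries or renamings on normal forms.

We give each rule for filling once, as a construction that makes sense in any model with enough structure. The same construction then serves as an equation of the syntax and as a definition in the glued model.

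*Scope.* We know of no published complete list of rules for HOTT, so giving one is part of our task. In our version the operations are indexed by dimension. The identity type of a function type is characterised by a definitional isomorphism, as in [1], so we do not perform the strictification planned there. The eliminator $\mathsf J$ is derived, and computes up to a path. We do not treat higher inductive types.

### 1.1 Structure of the Paper

Section 2 develops the cubes that are present in any model of relational parametricity. Section 3 constructs the filling operations and defines the theory. Section 4 defines normal forms, Section 5 builds the glued model, and Section 6 derives the theorem.

### 1.2 Related Work

Our treatment of parametricity is a relational variant of the global theory of [1], and our cubical nerve extends their global section functor to open terms. Altenkirch, Kaposi, Shulman and Üsküplü [2] outline a route to HOTT in which fibrancy is a higher coinductive type. The proof assistant Narya [16] implements normalisation by evaluation for theories of this kind. We are not aware of a previous normalisation proof for any version of HOTT. Our presentation differs from Narya's, and we do not verify that implementation.

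The filling constructions are adapted from the model of Bezem, Coquand and Huber (BCH) [4]. The use of open boxes as a type, in Problem 3.6, follows Huber's Kan structure on the universe [10]. Lemma 3.3(c) and the first step of Problem 3.5 follow [5]. Our Gel types are higher-dimensional Kan versions of the relation formers of [3, 7].

Normalisation by gluing for dependent types is developed in [9, 11]. Sterling and Angiuli [17] proved normalisation for Cartesian cubical type theory. We take from them the idea that reflection should receive a computable element on the locus where a neutral stops being neutral. Their theorem does not apply here: their syntax has an interval with diagonals, and with diagonals our rule (F3) fails. For observational equality with uniqueness of identity proofs, normalisation was proved by Pujet and Tabareau [14].

### 1.3 Metalanguage and Notation

We work in set theory with universes $\mathcal V_0\in\mathcal V_1\in\cdots$ and one more containing them all. Models are categories with families (CwFs), written with $\mathsf{Sub}$, $\mathsf{Ty}$, $\mathsf{Tm}$, $\diamond$ and $\triangleright$. Types have levels $\ell\in\mathbb N$. There is a unit type $\top$ at each level, and $\Sigma$ and $\Pi$ take the maximum of the levels. The symbol $=$ is definitional equality and $\cong$ is definitional isomorphism. We use variable names and omit weakenings.

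The objects of the BCH cube category are finite sets of *directions*. A morphism $K\to I$ is a function from $I$ to $K+\{0,1\}$ which is injective on the directions sent into $K$. These directions are called *live*. Formally the objects are $\{0,\dots,n-1\}$, and ordered subsets and sums are identified with them by their order.

A *face* of $\square^I$ fixes some directions at $0$ or $1$. We use the same letter for a face and for its set of live directions. Each morphism factors uniquely as a split epimorphism followed by a face. Hence sieves on $I$ are the same as *subcomplexes*, that is, sets of faces closed under subfaces. Examples are the boundary $\partial I$ and the open box
$$\sqcap=(\partial J\times\square^{i})\cup(\square^J\times\{i=\varepsilon\})\subseteq\square^{J+i},\qquad \varepsilon\in\{0,1\}.$$

## 2 Frames and their cubes

**Definition 2.1 (Frame).** A *frame* is a CwF with $\top$, $\Sigma$ and $\Pi$, satisfying $\beta$ and $\eta$, together with the following structure.

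**(F1)** An endofunctor $\forall$ on contexts that preserves the terminal object. Natural transformations $0,1:\forall\to\mathrm{id}$, $\mathsf R:\mathrm{id}\to\forall$ and $\mathsf S:\forall\forall\to\forall\forall$ satisfying, for $k=0,1$,
$$k\circ\mathsf R=\mathrm{id},\quad k_{\forall}\circ\mathsf S=\forall k,\quad \mathsf S\circ\mathsf R_{\forall}=\forall\mathsf R,\quad \mathsf S\circ\mathsf S=\mathrm{id},\quad \mathsf S_\forall\circ\forall\mathsf S\circ\mathsf S_\forall=\forall\mathsf S\circ\mathsf S_\forall\circ\forall\mathsf S .$$

**(F2)** For each $A:\mathsf{Ty}\,\Gamma$, a type $\mathsf{Id}\,A$ of the same level and an isomorphism
$$\forall(\Gamma\triangleright A)\;\cong\;\forall\Gamma\triangleright (a_0:A[0])\triangleright (a_1:A[1])\triangleright\mathsf{Id}\,A .$$
Under it, $\forall$ of the projection is the projection to $\forall\Gamma$, and $k_{\Gamma\triangleright A}$ is $(k_\Gamma,a_k)$. Both the type and the isomorphism are stable under substitution, with $\sigma$ acting as $\forall\sigma$.

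**(F3)** An inverse to the following map, which is obtained by applying $\forall$ to function application:
$$\mathsf{Id}(\Pi AB)(f_0,f_1)\;\longrightarrow\;\Pi\,a_0\,a_1\,(a_2:\mathsf{Id}\,A(a_0,a_1)).\ \mathsf{Id}\,B(a_2;\,f_0a_0,\,f_1a_1).$$

An *$I$-cube of $\Gamma$ in $\Delta$* is a substitution $\Delta\to\forall^I\Gamma$. The calculation in [1, §5.3], which only needs (F1), shows that these cubes form a cubical set, naturally in $\Delta$ and $\Gamma$. The $M$-cubes of $\forall^I\Gamma$ are the $(M+I)$-cubes of $\Gamma$. We write restriction on the right, and silently regard a cube as degenerate in any further directions.

For a subcomplex $\varphi$, a *$\varphi$-cube* is a compatible family of cubes indexed by the faces of $\varphi$. An *element of $A$ over* a $\varphi$-cube $\gamma$ is a $\varphi$-cube of $\Gamma\triangleright A$ that projects to $\gamma$.

By (F2), $\forall$ sends the pullback square of a context extension to a composite of three such squares. So the elements of $A[\sigma]$ over $\delta$ are those of $A$ over $\sigma\delta$, in every dimension. The elements of $\Sigma AB$ are pairs, because $\Gamma\triangleright\Sigma AB\cong\Gamma\triangleright A\triangleright B$.

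**Lemma 2.2 (Types of cubes).** *Let $\psi\subseteq\varphi\subseteq\square^I$, and let $\gamma$ be a $\varphi$-cube of $\Gamma$ in $\Delta$. There are types $A^\varphi$ over $\Delta$ and $A^{\varphi/\psi}$ over $\Delta\triangleright A^\psi$ with $A^\varphi\cong\Sigma A^\psi A^{\varphi/\psi}$. They are built from $A$ by substitution, $\top$, $\Sigma$ and $\mathsf{Id}$. The elements of $A^\varphi$ over an $M$-cube $\delta$ of $\Delta$ are naturally the elements of $A$ over the $(\square^M\times\varphi)$-cube $\gamma\delta$.*

*Proof.* By (F2), an $M$-cube of $\mathsf{Id}\,B$ is an $(M+d)$-cube of $B$ with prescribed faces $d=0$ and $d=1$. Put $\mathsf{Id}^\emptyset A=A$ and $\mathsf{Id}^{F+d}A=\mathsf{Id}(\mathsf{Id}^FA)$. By induction, an $M$-cube of $\mathsf{Id}^FA$ is an $(M+F)$-cube of $A$ prescribed on $\square^M\times\partial F$. List the faces $F$ of $\varphi$ outside $\psi$ by increasing dimension, in a fixed order. Let $A^{\varphi/\psi}$ be the iterated $\Sigma$ of the corresponding types $\mathsf{Id}^FA$, and let $A^\varphi=A^{\varphi/\emptyset}$. ∎

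*Outer directions.* Consider a construction that turns cubes in $\Delta$ into a cube in $\Delta$ and commutes with substitution in $\Delta$. In all our uses its inputs are represented by a context, by Lemma 2.2. So the construction is a single substitution. Applying $\forall^M$, we can run it on inputs that have further directions $M$, which we call *outer*. The result is natural in $M$ and satisfies the same boundary conditions.

**Lemma 2.3 (Cubes of functions).** *Let $\gamma$ be an $I$-cube of $\Gamma$ in $\Delta$, and let $f$ be an element of $\Pi AB$ over its boundary. Let $x$ be the generic element of $A$ over $\gamma$, in the context $\Delta\triangleright A^{\square^I}$. Then $g\mapsto g\,x$ is a bijection from the extensions of $f$ over $\gamma$ to the extensions of $f\,x$ over $(\gamma,x)$.*

*Proof.* We show that $\mathsf{Id}^I(\Pi AB)(f)\to\Pi(x:A^{\square^I}).\,\mathsf{Id}^IB(f\,x)$ is an isomorphism. This is trivial for $I=\emptyset$. For $I+d$, apply $\mathsf{Id}$ to the isomorphism for $I$, and then use (F3). By Lemma 2.2, the three resulting arguments together form an element of $A^{\square^{I+d}}$. ∎

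In particular, a cube of functions is determined by the applications of its faces to generic elements.

## 3 The theory

### 3.1 Filling

**Definition 3.1 (Filling structure).** A *filling structure* on $A:\mathsf{Ty}\,\Gamma$ consists of one operation for each ordered set $J$ and each $\varepsilon$. It takes a $(J+i)$-cube $\gamma$ of $\Gamma$ in $\Delta$ and an element $u$ of $A$ over $\gamma|_\sqcap$. It returns an element $\mathsf{fill}(u)$ over $\gamma$ that extends $u$, and it commutes with substitution in $\Delta$.

We call $u$ a *box* with *tube* $J$, and its maximal faces its *sides*. The side $i=\varepsilon$ is the *base*. The face $i=1-\varepsilon$ of the filler is the *lid*. When $J$ is empty, the lid is the transport of the base. We describe constructions for $\varepsilon=0$, the other case being symmetric.

**Problem 3.2.** *From filling structures on $A$ and $B$, construct filling structures on $\top$, $\Sigma AB$, $\mathsf{Id}\,A$ and $\Pi AB$, stably under substitution.*

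*Construction.* The case of $\top$ is trivial. For $\Sigma$, fill the first component and then fill the second over it. A box in $\mathsf{Id}\,A$ with tube $J$ is a box in $A$ with tube $J+d$, which we fill.

Let $u$ be a box in $\Pi AB$ over $\gamma$. We use Lemma 2.3 twice.

For the lid, take an element $a_1$ of $A$ over $\gamma|_{i=1}$. Fill backwards in direction $i$, with empty tube and outer directions $J$. This gives $\bar a$ over $\gamma$ with $\bar a|_{i=1}=a_1$. Put $b=\mathsf{fill}(u\,\bar a)$. The boundary of $b|_{i=1}$ is $u\,a_1$, so $g\,a_1:=b|_{i=1}$ defines a lid $g$.

For the interior, take an element $a$ over $\gamma$. Put $a_1=a|_{i=1}$ and form $\bar a$ and $b$ as above. For a new direction $j$, fill backwards in direction $i$ with tube $j$ and outer directions $J$. This gives $\alpha$ with
$$\alpha|_{i=1}=a_1,\qquad \alpha|_{j=0}=\bar a,\qquad \alpha|_{j=1}=a .$$
In $B$ over $(\gamma,\alpha)$, consider the box in direction $j$ with tube $J+i$. Its base is $b$. Its other sides are $u\,\alpha$ on $\sqcap\times\square^j$ and $g\,a_1$ on $i=1$. These agree on their intersections by the definitions of $b$ and $g$. The lid of this box lies over $(\gamma,a)$ and extends $u\,a$ and $g\,a_1$, as Lemma 2.3 requires. ∎

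A *Kan frame* is a frame in which every type has a filling structure, stable under substitution, and those of $\top$, $\Sigma$, $\mathsf{Id}$ and $\Pi$ are the ones just constructed. For the rest of this section we work in a Kan frame.

### 3.2 Identity Types

For $a,b:A$ put $(a\approx b):=(\mathsf{Id}\,A)[\mathsf R,a,b]$. Its elements are the lines from $a$ to $b$, and $\mathsf{refl}$ is the degenerate line. Contractibility and equivalences are defined from $\approx$ as usual [18].

**Lemma 3.3.**

(a) *For a box $u$, every boundary of a cube in $A^{\square/\sqcap}(u)$ has a filler. In particular, this type is contractible.*

(b) *The type $\approx$ has the eliminator $\mathsf J$, whose computation rule holds up to $\approx$.*

(c) *If $C:\mathsf{Ty}\,\Gamma$ is contractible, then every element of $C$ over the boundary of a cube $\gamma$ extends over $\gamma$.*

(d) *If $J\neq\emptyset$ or $v$ lies in the base, then the projection $A^\sqcap\to A^{\{v\}}$ to the vertex $v$ is an equivalence.*

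*The constructions commute with substitution.*

*Proof.* (a) A boundary in directions $L$, with $u$ degenerate in $L$, is a box in $A$ with tube $J+L$. Fill it. Taking $|L|=0$ and $|L|=1$ gives contractibility.

(b) By (a) with empty tube, each $z:\Sigma y.\,a\approx y$ is the end of a line $\lambda_z$ starting at $(a,\mathsf{refl})$. Define $\mathsf J$ by transporting the given element $p$ of the motive along $\lambda_z$.

For $z=(a,\mathsf{refl})$, part (a) gives a square with one side $\lambda_z$ and the other three degenerate. Fill in the motive over this square, in the direction of $\lambda_z$. The box has the transport filler over $\lambda_z$ and is constantly $p$ on its other two sides. Its lid joins the value of $\mathsf J$ to $p$.

(c) Apply the contraction to each face of the given boundary. In a new direction $i$, this gives a box whose base is the centre over $\gamma$ and whose rim at $i=1$ is the given boundary. Take its lid.

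For (d) we use two standard facts. Equivalences contain the isomorphisms and satisfy two-out-of-three. A projection $\Sigma XP\to X$ is an equivalence if and only if every $P(x)$ is contractible. These facts need the computation rule of $\mathsf J$ only up to $\approx$ (compare [6]). We fix proof terms for them once and for all; our results hold for any choice.

(d) By (a), adding the lid and interior of an open box to a subcomplex induces an equivalence on types of cubes. For a subcomplex $\varphi$, the product $\varphi\times\square^i$ is obtained from either of its ends by such steps, one for each face of $\varphi$ in order of dimension. So the base of $\sqcap$ is obtained in this way from any of its vertices, and $\sqcap$ is obtained from its base. This proves the claim for vertices of the base.

If $J\ne\emptyset$, any other vertex $v'$ is joined to a vertex $v$ of the base by an edge $e$ of $\sqcap$. Both projections out of $A^e$ are equivalences by (a). Apply two-out-of-three twice. ∎

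### 3.3 Gel Types and the Universe

Fix a context $\mathbb U$ and a type $\mathsf{El}$ over it, of level $\ell$.

**Definition 3.4 (Correspondences and Gel types).** Let $D$ be a nonempty ordered set of directions. A *correspondence* over $\Gamma$ consists of:

- a $\partial D$-cube $T$ of $\mathbb U$ in $\Gamma$;
- a type $R$ of level $\ell$ over $\Gamma\triangleright\mathsf{El}^{\partial D}(T)$;
- a proof $c$ that the projection $\Sigma\,\mathsf{El}^{\partial D}(T)\,R\to\mathsf{El}(T_v)$ is an equivalence for every vertex $v$.

A *Gel type* for it is a $D$-cube $G$ of $\mathbb U$ with boundary $T$, together with an isomorphism $\mathsf{ungel}:\mathsf{El}^{\square^D/\partial D}(G)\cong R$.

For $|D|=1$ a correspondence is a one-to-one correspondence between two types, and $G$ is an identification of them whose relation is $R$.

Let $\gamma$ be an $N$-cube of $\Gamma$. By Lemma 2.2, the elements of $\mathsf{El}$ over the $(N+D)$-cube $G\gamma$ are pairs $(a,r)$. Here $a$ is an element over the $(\square^N\times\partial D)$-cube $T\gamma$, and $r$ is an element of $R$ over $(\gamma,a)$. A restriction that keeps $D$ live acts on both components, and any other restriction returns a restriction of $a$. This description does not mention $G$, so we can speak of boxes of such pairs before $G$ has been constructed.

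**Problem 3.5 (Filling in Gel types).** *Suppose that $N+D=M+J+i$. Given a box $u$ of pairs on $\square^M\times\sqcap$, construct a filler. It must be natural for restrictions of $M$ that keep $D\cap M$ live. For $d\in D\cap M$, its face $d=k$ must be the filler in $\mathsf{El}$ of $u|_{d=k}$.*

*Construction.* First fill each of the faces $d=k$ for $d\in D\cap M$, as prescribed. This takes place over $T\gamma$. These fillers extend $u$, and they agree with each other by naturality in outer directions. So we have a box with tube $J+(D\cap M)$ and outer directions $M\setminus D$.

If $i\notin D$, this box contains $\square^N\times\partial D$, so it determines $a$. What remains is a box in $R$ over $(\gamma,a)$, with tube $J\setminus D$ and direction $i$. Fill it.

If $i\in D$, let $\sqcap'\subseteq\square^D$ be the open box in direction $i$ with the same $\varepsilon$. For $w:\mathsf{El}^{\sqcap'}(T)$ put
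$$C(w)=\Sigma\big(l:\mathsf{El}^{\partial D/\sqcap'}(w)\big).\,R(w,l).$$
The projection from $\Sigma w.\,C(w)$ to a vertex of the base is an equivalence by $c$. By Lemma 3.3(d) and two-out-of-three, so is the projection to $w$. Hence $C(w)$ is contractible. Our box consists of an $N$-cube $w$ and an element of $C$ over $\square^{M\setminus D}\times\partial(J\setminus D)$. Extend the latter by Lemma 3.3(c).

In both cases the last step has outer directions $M\setminus D$. It depends neither on the names nor on the order of the directions in $D\cap M$. This gives naturality. ∎

**Problem 3.6 (Filling in the universe).** *Suppose that every correspondence has a Gel type, stably under substitution. Construct a filler for each box $T$ in $\mathbb U$.*

*Construction.* If $J=\emptyset$, take the degenerate line on the base. Otherwise let $\mathsf{rim}=\partial J\times\{i=1\}$, and put $R'(a)=\mathsf{El}^{\sqcap/\mathsf{rim}}(a)$ for $a:\mathsf{El}^{\mathsf{rim}}$. The total space of $R'$ is isomorphic to $\mathsf{El}^\sqcap$. By Lemma 3.3(d) it is therefore a correspondence in the directions $J$. Its Gel type is the lid.

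The box and the lid form a $\partial(J+i)$-cube $T'$. By $\mathsf{ungel}$, an element of $\mathsf{El}$ over $T'$ consists of some $w:\mathsf{El}^\sqcap$ and some $r:R'(w|_{\mathsf{rim}})$. The box $w$ itself also gives an element of $R'(w|_{\mathsf{rim}})$, so we can put $R''(w,r)=(w\approx r)$.

The total space of $R''$ projects to $\mathsf{El}^\sqcap$ with contractible fibres, and every vertex lies in $\sqcap$. By Lemma 3.3(d), $R''$ is a correspondence in the directions $J+i$. Its Gel type is the filler. ∎

### 3.4 Definition and Univalence

**Definition 3.7 (HOTT).** A model of HOTT is a Kan frame with the following structure, all of it stable under substitution.

**(H1)** Universes $\mathsf U_\ell$ of level $\ell+1$, with natural bijections $\mathsf{Ty}_\ell\,\Gamma\cong\mathsf{Tm}\,\Gamma\,\mathsf U_\ell$ sending a type to its *code*. We put $\mathbb U_\ell=\diamond\triangleright\mathsf U_\ell$ and write $\mathsf{El}$ for the generic type over it.

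**(H2)** A type $\mathbb N$ of level $0$ with $0$ and $\mathsf{suc}$. For every $I$, the type $\mathbb N^{\square^I}$ has a dependent eliminator $\mathsf{rec}_I$ for the constructors $0$ and $\mathsf{suc}$, with the two $\beta$ rules. Here the constructors act on cubes and boxes face by face. Filling satisfies $\mathsf{fill}(0)=0$ and $\mathsf{fill}(\mathsf{suc}\,u)=\mathsf{suc}(\mathsf{fill}\,u)$.

**(H3)** A Gel type $G$ for every correspondence in $\mathbb U_\ell$. For every $\gamma$ and every decomposition $N+D=M+J+i$, filling in $\mathsf{El}$ over $G\gamma$ is given by Problem 3.5.

**(H4)** Filling in $\mathsf U_\ell$ is given by Problem 3.6.

The operation $\mathsf{rec}_\emptyset$ is ordinary induction. In dimension one, (H2) says that $\mathsf{Id}\,\mathbb N$ is the inductive family generated by $0$ and $\mathsf{suc}$.

Lemma 2.2 turns every premise above into an ordinary typed argument. So this is a generalised algebraic theory [8] with a recursively enumerated signature. It has no equations between sorts and none between contexts. Its syntax $\mathsf{Syn}$ is the initial model, which consists of well-formed expressions modulo derivable equality.

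**Proposition 3.8.** *Function extensionality and univalence hold in every model.*

*Proof.* Suppose $h:\Pi x.\,f\,x\approx g\,x$. By (F3), to prove $f\approx g$ we need a line from $f\,a_0$ to $g\,a_1$ over each $a_2:a_0\approx a_1$. This is obtained from $h$ by $\mathsf J$.

For an equivalence $e:A\to B$, the relation $e\,a\approx b$ is a correspondence. Its Gel type is a path $\mathsf{ua}(e):A\approx B$. Applying $\mathsf{ungel}$ to the transport filler shows that transport along $\mathsf{ua}(e)$ is pointwise equal to $e$. Being an equivalence is a proposition, so $A\simeq B$ is a retract of $A\approx B$. Hence $\Sigma B.\,A\simeq B$ is a retract of a contractible type. This last argument is due to Licata [12]; see also [5]. ∎

## 4 Normal forms

All cubes in this section are cubes of $\mathsf{Syn}$.

*Stages.* A *telescope* $\Delta$ is a finite list of entries $(F,A)$, where $A$ is an $F$-cube of some $\mathbb U_\ell$ in the context formed by the earlier entries. Such an entry extends the context by $\mathsf{El}^{\square^F}(A)$, and so provides a *generic* element over $A$. We write $\Delta$ also for the resulting context. A *stage* is a pair $(\Delta,M)$.

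A normal form at $(\Delta,M)$ will be a finite tree denoting a pair $(A,a)$. Here $A$ is an $M$-cube of a universe in $\Delta$, and $a$ is an element over $A$. Codes are the case where $A$ is $\mathsf U_\ell$. The nodes of a tree carry only finite labels: levels, de Bruijn indices, directions and cube morphisms.

We use three conventions.

- A normal form of a $\varphi$-cube is a list of normal forms of its maximal faces.
- An argument $f$ that is a cube of functions out of $A$ is given by an *abstraction*. This lists, for each face $F$ of $\square^M$, a normal form of $f|_F\,x$ at the stage $((\Delta,(F,A|_F)),F)$, where $x$ is the new generic element. Type families count as functions into a universe.
- A node may single out an ordered list of directions of its stage, which it then records. Its premises are taken in the remaining directions, in their inherited order, followed where needed by the chosen ones.

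The type formers and their operations are as follows. Each operation is annotated with the parameters $\pi$ of its type.

| Former | Parameters $\pi$ | Introduction | Elimination |
|---|---|---|---|
| $\top$ | | $\mathsf{tt}$ | |
| $\Sigma$ | $A,B$ | $\mathsf{pair}(\pi;a,b)$ | $\mathsf{fst}(\pi;e)$, $\mathsf{snd}(\pi;e)$ |
| $\Pi$ | $A,B$ | $\mathsf{lam}(\pi;f)$ | $\mathsf{app}(\pi;e,a)$ |
| $\mathsf{Id}$ | $A,a_0,a_1$ | $\mathsf{path}(\pi;a)$ | $\mathsf{at}_d(\pi;e)$ |
| $\mathsf{Gel}_D$ | $T,R,c$ | $\mathsf{gel}_D(\pi;a,r)$ | $\mathsf{ungel}(\pi;e)$ |
| $\mathbb N$ | | $0$, $\mathsf{suc}(n)$ | $\mathsf{rec}_I(P,z,s;e)$ |

The operation $\mathsf{path}$ turns an $(M+d)$-cube of $A$ into an $M$-cube of $\mathsf{Id}(\pi)$, and $\mathsf{at}_d$ goes the other way. The nodes $\mathsf{at}_d$, $\mathsf{Gel}_D$ and $\mathsf{gel}_D$ single out the directions in their subscripts. The argument $e$ of $\mathsf{rec}_I$ is an $(M+I)$-cube of $\mathbb N$. Its motive $P$ and its uncurried step $s$ are abstractions.

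**Definition 4.1 (Normal and neutral forms).** These are generated mutually by the following clauses.

1. If $x$ is the generic element of an entry $(F,A)$ and $f:M\to F$, then $x\cdot f$ is neutral.
2. An elimination is neutral if $e$ is neutral and its other arguments are normal.
3. Let $u$ be a box, possibly with outer directions, over a cube of types $A$. Suppose given normal forms of its sides. Suppose also that either a neutral form of $A$ is given, or $A$ is $\mathbb N$ and the normal form of some side is neutral. Then the filler and the lid of $u$ are neutral. These nodes single out $J+i$ and $J$, respectively.
4. An introduction with normal arguments is normal. A type former, including $\mathsf U_\ell$, applied to normal parameters is a normal code.
5. A neutral form is normal if its type is $\mathbb N$, a universe, or a type with a neutral form. In the last case that form is recorded.

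**Lemma 4.2.** *At a given stage, a tree denotes at most one pair $(A,a)$.*

*Proof.* By induction on the tree. In each clause the conclusion is determined by the label and by what the premises denote. The domain of an abstraction is determined by the label and the earlier premises, and the function is then determined by Lemma 2.3. ∎

## 5 Gluing

### 5.1 The Glued Frame

A *restriction* $(\Delta',M')\to(\Delta,M)$ consists of a morphism $M'\to M$, subject to $\Delta$ being a prefix of $\Delta'$. It *lies in* a subcomplex of $\square^M$ if that morphism does. From now on, presheaves are taken over stages and restrictions.

Put $(\forall X)(\Delta,M)=X(\Delta,M+d)$. The transformations of (F1) are induced by the cube category. The *nerve*
$$\mathsf N\Gamma(\Delta,M)=\mathsf{Sub}\,\Delta\,(\forall^M\Gamma)$$
commutes with $\forall$ and with these transformations.

Let $X\to\mathsf N\mathbb U_\ell$ be a map of presheaves, written $x\mapsto A_x$. A *family* over it assigns to each $x$, and each element $a$ over $A_x$, a set $A^\bullet(x,a)\in\mathcal V_\ell$ of *witnesses* for $a$. It also has functorial restriction maps.

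We define a frame $\mathcal G$ with a strict morphism to $\mathsf{Syn}$.

- A context is a syntactic context $\Gamma$ with a presheaf $X$ over $\mathsf N\Gamma$. A substitution is a syntactic substitution with a map of presheaves over it. The functor $\forall$ acts on both components.
- A type is a syntactic type $A$ with a family over the map $X\to\mathsf N\Gamma\to\mathsf N\mathbb U_\ell$ given by its code. Substitution is reindexing. The extension $X.A$ consists of the triples $(x,a,a^\bullet)$.
- A term is a syntactic term with a natural choice of witnesses.
- Witnesses for $\top$ and $\Sigma$ are the empty tuple and pairs.
- A witness for $f:\Pi AB$ at $x$ sends each restriction $r$, and each $(a,a^\bullet)$ over $x\cdot r$, to a witness for $(f\cdot r)\,a$, naturally in $r$.
- A witness for $\mathsf{Id}\,A$ at $(\Delta,M)$ is a witness for $A$ at $(\Delta,M+d)$ with the prescribed faces.

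This is the usual gluing of CwFs [11], and (F2) holds by construction.

To check (F3), consider a witness for $\Pi AB$ at $(\Delta,M+d)$ with prescribed faces. Its values are prescribed on the restrictions where $d$ is not live. The others are, up to renaming, of the form $r+\mathrm{id}_d$. Naturality says exactly that the values on these are natural in $r$ and have the prescribed faces. This is a witness for the right-hand side of (F3).

*Splitting restrictions.* We will use the left adjoint $X\otimes\square^I$ of $\forall^I$. Its elements at $(\Delta,K)$ are pairs $(x,h)$, where $h:K\to I$ and $x\in X(\Delta,K')$. Here $K'$ is $K$ without the images of the live directions of $h$.

When $X$ is represented by $(\Delta,M)$, this presheaf is represented by $(\Delta,M+I)$. So a restriction of $(\Delta,M+I)$ is a pair $(g,h)$, whose *outer part* $g$ is a restriction of $(\Delta,M)$. It lies in $\psi\times\square^I$ if and only if $g$ lies in $\psi$. Consequently, a compatible system of witnesses on $\psi\times\square^I$ is the same as a compatible system on $\psi$ of witnesses with the extra directions $I$.

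### 5.2 Computable Families

Let $a$ be an element over $A_x$, where $x\in X(\Delta,M)$. A *partial witness* $(\varphi,b,e)$ for $a$ consists of:

- a subcomplex $\varphi\subseteq\square^M$, called the *locus*;
- witnesses $b_f$ for $a\cdot f$, for the restrictions $f$ in $\varphi$, such that $b_f\cdot g=b_{fg}$;
- neutral forms $e_f$ of $a\cdot f$, for the restrictions $f$ not in $\varphi$.

The forms $e_f$ are not required to be related to each other. Partial witnesses are restricted by precomposition.

**Definition 5.1 (Computable family).** A computable family is a family with the following structure.

**(C1)** For each $x$, a normal form of the code $A_x$.

**(C2)** For each witness $a^\bullet$ for $a$, a normal form ${\downarrow}a^\bullet$ of $(A_x,a)$.

**(C3)** For each partial witness for $a$, a witness ${\uparrow}(\varphi,b,e)$ for $a$. This operation commutes with restriction, and it returns $b_{\mathrm{id}}$ when $\varphi=\square^M$.

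**(C4)** For each $x\in X(\Delta,M+J+i)$ and each compatible system of witnesses for a box $u$ on $\square^M\times\sqcap$, a witness for $\mathsf{fill}(u)$ that extends the system. This operation is natural in $(\Delta,M)$.

No naturality is asked of (C1) and (C2). Condition (C3) implies that ${\uparrow}(\varphi,b,e)$ extends $b$. By Lemma 2.2, (C4) is the same as a filling structure in $\mathcal G$ that lies over the syntactic one. Computable families can be reindexed along any map $X'\to X$.

*Abstractions.* Let $A$ be computable and let $F$ be a face of the stage of $x$. In the telescope extended by $(F,A_x|_F)$, the generic element has the *generic witness* ${\uparrow}(\emptyset,b,e)$, where $b$ is empty and $e$ is given by clause 1.

Given a computable family $B$ over $X.A$, we apply (C1) for $B$ at these generic witnesses and obtain an abstraction of $B$. Given a witness for a function, we apply it to the generic witnesses and use (C2), obtaining an abstraction of the function.

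In this way, computable parameters of any type former have a normal form $\pi(x)$ at each $x$. Below, every node that we build is annotated with $\pi$ at the relevant restriction of $x$, and we omit these annotations.

**Problem 5.2.** *Make $\top$, $\Sigma AB$, $\Pi AB$ and $\mathsf{Id}\,A$ computable when $A$ and $B$ are.*

*Construction.* In each case (C1) is the former applied to $\pi(x)$. For (C4) we apply Problem 3.2 in $\mathcal G$. The result lies over the same construction in $\mathsf{Syn}$, which is the syntactic filling by the equations of a Kan frame.

For (C2) we use $\mathsf{tt}$, the pair of the reified components, $\mathsf{lam}$ of the abstraction, and $\mathsf{path}$ of the reified $(M+d)$-cube, respectively. It remains to define ${\uparrow}(\varphi,b,e)$. For $\top$ there is only one choice.

For $\Sigma$, first reflect in $A$ with locus $\varphi$, using the first components of $b$ and the neutrals $\mathsf{fst}(e_f)$. The result extends those first components. So we can reflect in $B$ over it, using the second components and $\mathsf{snd}(e_f)$.

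For $\Pi$, send a restriction $r$ and a witness $a^\bullet$ to
$${\uparrow}\Big(r^*\varphi,\ \big(b_{rg}(a^\bullet\cdot g)\big)_g,\ \big(\mathsf{app}(e_{rg},{\downarrow}(a^\bullet\cdot g))\big)_g\Big).$$

For $\mathsf{Id}$, reflect in $A$ at $(\Delta,M+d)$ with locus $(\varphi\times\square^d)\cup(\square^M\times\partial d)$. On this locus use $b$ and the two prescribed faces, which are compatible. A restriction outside the locus has $d$ live and has its outer part $g$ outside $\varphi$. There we use $\mathsf{at}_d(e_g)$.

Each input is a function of the restriction at which it is used, so these operations commute with restriction. When $\varphi$ is the whole cube they return $b_{\mathrm{id}}$, by the same property of $A$ and $B$. ∎

These definitions only refer to the values of $A$ and $B$ over restrictions of $x$, so they are stable under substitution. Keeping the contexts of $\mathcal G$ and taking computable types, we obtain a Kan frame $\mathcal C$ over $\mathsf{Syn}$. It remains to equip $\mathcal C$ with (H1)–(H4).

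### 5.3 Natural Numbers

**Problem 5.3.** *Construct (H2) in $\mathcal C$.*

*Construction.* Let $\mathsf{pred}$ be the syntactic predecessor. A witness for an $M$-cube $n$ consists of:

- subcomplexes $\square^M=\sigma_0\supseteq\sigma_1\supseteq\cdots$, eventually empty, such that $\mathsf{pred}^kn=\mathsf{suc}(\mathsf{pred}^{k+1}n)$ on $\sigma_{k+1}$;
- subcomplexes $\zeta_k\subseteq\sigma_k$, disjoint from $\sigma_{k+1}$, such that $\mathsf{pred}^kn=0$ on $\zeta_k$;
- a neutral form of $(\mathsf{pred}^kn)\cdot f$ for each restriction $f$ that lies in $\sigma_k$ but not in $\zeta_k\cup\sigma_{k+1}$.

The *height* of the witness is the least $k$ with $\sigma_k=\emptyset$. Restriction is by pullback and does not increase the height. The witness $0^\bullet$ has $\zeta_0=\square^M$, and $\mathsf{suc}^\bullet$ shifts all the data up by one.

Every witness is of exactly one of three kinds. It is $0^\bullet$; or it is $\mathsf{suc}^\bullet$ of a unique witness of smaller height; or it carries a neutral form of $n$ itself. The first two kinds are preserved by restriction.

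(C1) is the code $\mathbb N$. The trichotomy defines $\downarrow$ by recursion on the height. To reflect $(\varphi,b,e)$, keep the data of $b$ on $\varphi$, enlarge $\sigma_0$ to $\square^M$, and use $e$ outside $\varphi$. The height is finite because $\varphi$ has finitely many faces.

*Filling.* We recurse on the greatest height of a side of the box $u$. Let $\psi_0\subseteq\square^M$ consist of the outer faces on which all sides are $0^\bullet$. Let $\psi_s$ consist of those on which all sides are successors. We reflect the syntactic filler with locus
$$\chi=\big((\psi_0\cup\psi_s)\times\square^{J+i}\big)\cup(\square^M\times\sqcap).$$
Over $\psi_0$ we use $0^\bullet$. Over $\psi_s$ we use $\mathsf{suc}^\bullet$ of the filler of the box of predecessors. On the box we use $u$. These are compatible, and they are witnesses for the syntactic filler by the equations in (H2).

Let $(g,h)$ lie outside $\chi$. Then $J$ is live and $i$ is live or equal to $1-\varepsilon$, so this restriction gives the filler or the lid of $u\cdot g$. The base meets every other side, and $g$ lies in neither $\psi_0$ nor $\psi_s$. Hence some side of $u\cdot g$ is of the third kind, and clause 3 supplies a neutral form. The two equations for filling hold because in those cases $\chi$ is the whole cube.

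*Elimination.* By Lemma 2.2, an argument of $\mathsf{rec}_I$ at $(\Delta,M)$ is a witness $n^\bullet$ at $(\Delta,M+I)$. We recurse on its height. Let $\psi_0$ and $\psi_s$ consist of the faces $F$ of $\square^M$ such that $F\times\square^I$ lies in $\zeta_0$ and in $\sigma_1$, respectively.

Reflect in the motive with locus $\psi_0\cup\psi_s$. On $\psi_0$ use the base case, and on $\psi_s$ apply the step to the recursive result. For $g$ outside the locus, $n^\bullet\cdot(g+\mathrm{id})$ carries a neutral form $e$. There we use $\mathsf{rec}_I(P,z,s;e)$, with $P$, $z$ and $s$ reified at $g$. The $\beta$ rules hold because in those cases the locus is the whole cube.

Both operations are natural, by induction on the height and by the naturality of $\uparrow$. ∎

### 5.4 Gel Types

Let $\mathbb U_\ell^\bullet(s)$ be the set of cubes $A\in\mathsf N\mathbb U_\ell(s)$ together with a computable family over the corresponding map from the representable presheaf on $s$. This is a presheaf by reindexing, and its values lie in $\mathcal V_{\ell+1}$.

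Each item of Definition 5.1, and each of its equations, concerns one element $x$ and its restrictions. So computable families over $X\to\mathsf N\mathbb U_\ell$ correspond naturally to lifts $X\to\mathbb U_\ell^\bullet$. Thus $(\mathbb U_\ell,\mathbb U^\bullet_\ell)$ is a context of $\mathcal C$ that classifies the types of level $\ell$. We do not yet know that it comes from a type.

**Problem 5.4.** *Construct (H3) in $\mathcal C$ for this context.*

*Construction.* Let $(T,R,c)$ be a correspondence over $(\Gamma,X)$. By adjunction, $T$ is a computable family over $X\otimes\partial D$. We have to extend it to $X\otimes\square^D$, over the syntactic Gel type.

On $X\otimes\partial D$ we use $T$ with all its structure. The other elements are those where $D$ is live. Such an element is, up to renaming, an $x\in X(\Delta,N)$ seen at the stage $(\Delta,N+D)$. A syntactic element over it is a pair $(a,r)$.

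We define a witness for $(a,r)$ to be a pair $(a^\bullet,r^\bullet)$. Here $a^\bullet$ is a compatible system of $T$-witnesses for $a$, and $r^\bullet$ is an $R$-witness for $r$ over $(x,a^\bullet)$. Restrictions act as in Section 3.3. The second projection gives the isomorphism $\mathsf{ungel}$.

(C1) is $\mathsf{Gel}_D(\pi(x))$, and (C2) is $\mathsf{gel}_D({\downarrow}a^\bullet,{\downarrow}r^\bullet)$.

For (C3), take a partial witness $(\varphi,b,e)$. Restrict it to each face $\square^N\times F$ with $F$ in $\partial D$, and reflect in $T$. The results are compatible by naturality of $\uparrow$, so they form $a^\bullet$. Next let $\psi$ consist of the faces $F'$ of $\square^N$ with $F'\times\square^D\subseteq\varphi$. Over $\psi$, the first components of $b$ agree with $a^\bullet$. So we can define $r^\bullet$ by reflecting in $R$ with locus $\psi$. We use the second components of $b$ on $\psi$, and $\mathsf{ungel}(e_{g+\mathrm{id}})$ outside it.

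This commutes with restrictions that keep $D$ live, by naturality of $\uparrow$ in $T$ and $R$. It commutes with the other restrictions by the definition of $a^\bullet$. It returns $b_{\mathrm{id}}$ when $\varphi$ is the whole cube.

For (C4), apply Problem 3.5 in the Kan frame $\mathcal C$. That construction uses only $T$, $R$ and $c$, which are already computable. Its two stated properties give naturality for all outer restrictions, including those that land in $X\otimes\partial D$. By (H3) in $\mathsf{Syn}$ it lies over the syntactic filler, and (H3) holds in $\mathcal C$ by definition.

Everything is defined pointwise in $x$, and so is stable under substitution. ∎

### 5.5 Universes

**Problem 5.5.** *Construct (H1) and (H4) in $\mathcal C$.*

*Construction.* A witness for a code $A$ is an element of $\mathbb U^\bullet_\ell$ over $A$. The classifying property of $\mathbb U^\bullet_\ell$ gives the bijection in (H1). We make this family computable.

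(C1) is the code $\mathsf U_\ell$. For (C2), take (C1) of the given computable family at the identity restriction. For (C4), apply Problem 3.6 in $\mathcal C$. This is possible by Problem 5.4, since the construction only uses $\mathbb U_\ell$ as a context. The result lies over the syntactic filler by (H4) in $\mathsf{Syn}$, and (H4) holds in $\mathcal C$ by definition.

For (C3), let $(\varphi,B,E)$ be a partial witness for a code $A$ at a stage $s$. So $B$ is a computable family over the restrictions in $\varphi$, and $E_f$ is a neutral form of $A\cdot f$ for the others. We extend $B$ to all restrictions of $s$, and call the result the *neutral family*.

At a restriction in $\varphi$ we use $B$ with all its structure. At a restriction $f$ outside $\varphi$, a witness for $a$ is a partial witness $(f^*\varphi,b,e)$ for $a$ whose components $b_g$ are $B$-witnesses. Its restriction along $g$ is $b_g$ if $fg$ lies in $\varphi$, and is the restricted partial witness otherwise.

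At such an $f$, (C1) is $E_f$. For (C2), apply clause 5 to $e_{\mathrm{id}}$ and $E_f$.

To reflect a partial witness $(\chi,c,e')$ at $f$, we define $b$ and $e$ as follows.

- If $fg$ lies in $\varphi$, then $b_g$ is the reflection in $B$ of $(\chi,c,e')\cdot g$.
- If $fg$ is outside $\varphi$ and $g$ lies in $\chi$, then $e_g$ is the neutral form that $c_g$ carries at the identity.
- Otherwise $e_g=e'_g$.

This commutes with restriction, and it returns $c_{\mathrm{id}}$ when $\chi$ is the whole cube.

For (C4), let $f:(\Delta,M+J+i)\to s$ and let $u$ be a box over $f$. Let $\psi$ consist of the faces $F$ of $\square^M$ such that $f$ maps $F\times\square^{J+i}$ into $\varphi$. Using the reflection just defined, reflect the syntactic filler with locus
$$\chi=(\psi\times\square^{J+i})\cup(\square^M\times\sqcap).$$
Over $\psi$ we use the fillers of $B$, which are compatible by naturality. On the box we use $u$.

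A restriction $(g,h)$ outside $\chi$ gives the filler or the lid of $u\cdot g$. Since $g$ is outside $\psi$, the cube of types under that box has the neutral form $E_{f(g+\mathrm{id})}$. So clause 3 applies, with the sides reified by (C2).

This filling is natural in $(\Delta,M)$, and it is the filling of $B$ when $f$ lies in $\varphi$. Note that the lid may lie in $\varphi$ although the whole cube does not, as in the example of the introduction. In that case naturality of $\uparrow$ says that the lid is obtained by reflection in $B$.

The whole construction commutes with restriction of $s$, and it returns $B$ when $\varphi$ is the whole cube. This is (C3) for the universe. ∎

Hence $\mathcal C$ is a model of HOTT with a strict morphism to $\mathsf{Syn}$. By initiality this morphism has a section.

## 6 Consequences of the model

The section gives a presheaf $\Gamma^\bullet$ over $\mathsf N\Gamma$ for each context $\Gamma$, and a map $\sigma^\bullet$ for each substitution $\sigma$.

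We define $\rho_\Delta\in\Delta^\bullet(\Delta,\emptyset)$, lying over the identity, by recursion on the telescope $\Delta$. Given $\rho_\Delta$, each $M$-cube $\theta$ of a context $\Theta$ in $\Delta$ has the witness
$$[\![\theta]\!]=\theta^\bullet(\rho_\Delta)\in(\forall^M\Theta)^\bullet(\Delta,\emptyset)=\Theta^\bullet(\Delta,M).$$
For a new entry $(F,A)$, we weaken $\rho_\Delta$ and extend it by the generic witness of the computable family $[\![A]\!]$, using Lemma 2.2.

By construction, $[\![-]\!]$ commutes with restrictions and with all operations of the theory. It sends generic elements to generic witnesses. For a pair $(A,a)$ it gives a computable family $[\![A]\!]$ and a witness $[\![a]\!]$ in that family.

**Theorem 6.1 (Normalisation).** *At each stage, every pair $(A,a)$ has exactly one normal form, namely ${\downarrow}[\![a]\!]$.*

*Proof.* By (C2), ${\downarrow}[\![a]\!]$ is a normal form of $(A,a)$. For uniqueness, say that a witness is *headed by* a neutral form $e_0$ if it equals ${\uparrow}(\varphi,b,e)$ with $\varphi$ a proper subcomplex and $e_{\mathrm{id}}=e_0$. We prove two statements by simultaneous induction on Definition 4.1.

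- If $\nu$ is a normal form of $(A,a)$, then ${\downarrow}[\![a]\!]=\nu$.
- If $e_0$ is a neutral form of $(A,a)$, then $[\![a]\!]$ is headed by $e_0$.

Generic elements are sent to generic witnesses. So the induction hypothesis shows that each abstraction and each parameter list in a premise is the one computed in Section 5.2. We use this in all the cases below.

*Clause 1.* The witness is a restriction of a generic witness, whose locus is empty. The claim follows from naturality of $\uparrow$.

*Clause 2.* The witness of the principal argument is headed. Its family is the one constructed for the relevant type former, because $[\![-]\!]$ commutes with that former.

By Problems 5.2 and 5.4, a projection, an application, $\mathsf{at}_d$ or $\mathsf{ungel}$ of this witness is again a reflection. Its locus is proper, and its neutral form at the identity is the given elimination. For $\mathsf{at}_d$ we also restrict along the renaming that puts $d$ in its recorded place.

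For $\mathsf{rec}_I$, a headed number is of the third kind. So the identity lies outside $\psi_0\cup\psi_s$, and Problem 5.3 gives the claim.

*Clause 3.* If the cube of types is neutral, its witness is headed. It is therefore a neutral family, with the identity outside its locus. If instead the type is $\mathbb N$ and some side is neutral, then the witness of that side is of the third kind.

In both cases the filler is a reflection with locus $\chi$, and the outer identity lies outside $\psi$, or outside $\psi_0\cup\psi_s$. So neither the whole cube nor its lid lies in $\chi$. The neutral forms used there are the given ones. The claim follows by naturality of $\uparrow$.

*Clause 4.* On each former, (C1) returns that former applied to the reified parameters, and (C2) returns its introduction applied to the reified components. Apply the induction hypothesis.

*Clause 5.* The witness is headed by $e_0$. For $\mathbb N$ and for a universe, $\downarrow$ returns $e_0$ by inspection. If the type has a neutral form, then its witness is the neutral family headed by that form, and $\downarrow$ returns $e_0$ annotated with it. ∎

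Every context is isomorphic to a telescope with entries of dimension $0$. The isomorphism is computed by recursion on the expression for the context, using $\forall\diamond\cong\diamond$ and (F2). So the theorem and Lemma 4.2 give a bijection between the terms of a type and their normal forms, in any context.

**Theorem 6.2 (Decidability).** *Definitional equality of well-formed expressions of HOTT is decidable. It is also decidable whether a fully annotated expression is well formed.*

*Proof.* Derivable equations can be enumerated, and the side conditions in Definition 4.1 are such equations. So the normal forms of a given term can be searched for. By Theorem 6.1 the search terminates, and its result depends only on the equality class of the term. By Lemma 4.2, two terms are equal exactly when the resulting trees are.

Types are compared through their codes. A substitution into a telescope is a list of terms. No axiom equates contexts, so two contexts are equal exactly when they have the same outermost operation and equal arguments.

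To check an expression, check its arguments recursively and compare the sort of each with the sort required by the operation. There are no equations between sorts, so this is a comparison of well-formed indices. ∎

**Corollary 6.3 (Injectivity).** *In any context, $\Pi AB=\Pi A'B'$ implies $A=A'$ and $B=B'$. The same holds for $\Sigma$ and $\mathsf{Id}$, and for Gel types formed in the same directions. Types built by different formers are not equal.*

*Proof.* The parameters have normal forms, so clause 4 gives a normal form of each side. These coincide by Theorem 6.1. Now apply Lemma 4.2 to their subtrees. ∎

**Corollary 6.4 (Canonicity).** *Every closed term of $\mathbb N$ equals a unique numeral.*

*Proof.* A neutral form is either a variable or has a neutral subtree in the same telescope. So there are no neutral forms in the empty telescope, in any dimension. The normal form of a closed number is therefore built from $0$ and $\mathsf{suc}$. ∎

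Together with Proposition 3.8, this proves the main theorem.

## 7 Future work

Three extensions would bring the theorem closer to the practice of HOTT.

- *Higher inductive types.* They need filling rules that keep them in the same universe as their parameters.
- *A finite signature.* Our rules are indexed by dimension. The higher coinductive definition of fibrancy in [2] suggests a finite alternative, whose eliminations should fit our treatment of loci.
- *Strict rules.* One would like (F3) to be an equation between types.

Our decision procedure is a search. The glued model has the shape of a normalisation-by-evaluation algorithm, and comparing that algorithm with Narya's is a natural next step. An explicit description of the kind given for cubical normal forms in [13] would help here.
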